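\documentclass[a4paper,12pt]{article}
\usepackage[margin=30truemm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\ord}{\operatorname{ord}}

\title{Topological rigidity of automorphisms\\ of K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that almost every small deformation of a Kummer automorphism is topologically rigid: if it is topologically conjugate to an automorphism of a projective surface, then the two are conjugate by a holomorphic or antiholomorphic isomorphism. This applies to $18$-dimensional families of K3 surfaces with generic Picard number $2$. The same rigidity holds for every positive entropy automorphism of a projective K3 surface with an isolated periodic curve joining two saddles.
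\end{abstract}

\section{Introduction}
Let $f$ be an automorphism of a smooth complex projective surface $X$. Its \textit{dynamical degree} $\lambda(f)$ is the spectral radius of $f^*$ on $H^2(X,\bC)$. Gromov and Yomdin identified $\log\lambda(f)$ with the topological entropy, so $\lambda(f)$ is invariant under topological conjugacy. When $\lambda(f)>1$, there is a unique invariant probability measure $\mu_f$ of maximal entropy \cite{Cantat2001}.

Much is known about the values of this invariant on K3 surfaces. For Picard number $2$, Y.~Takada \cite{Takada} has determined all of them, completing work of K.~Hashimoto, J.~Keum and K.~Lee \cite{HKL}. However, the dynamical degree is constant in families, and these have dimension up to $18$. To classify the automorphisms as dynamical systems, one has to know how much more of the pair $(X,f)$ the topological dynamics remembers. On tori it can forget the complex structure: a matrix in $\mathrm{SL}_2(\bZ)$ defines the same topological system on $C\times C$ for every elliptic curve $C$. In this article, we show that on K3 surfaces it can remember everything.

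Suppose that $\lambda(f)>1$. We call $f$ \textit{topologically rigid} if the following holds. For every automorphism $f'$ of a smooth projective surface $X'$ and every homeomorphism $h:X\to X'$ with $hf=f'h$, there is a holomorphic or antiholomorphic isomorphism $H:X\to X'$ such that
\[ Hf=f'H \quad\text{and}\quad H=h \text{ on } \supp\mu_f. \]
Here $h$ has no regularity, and $f'$ need not be close to $f$. We do not ask that $H=h$ everywhere, because $h$ can be modified inside a rotation domain; see \cite{Cao} for such domains on projective K3 surfaces.

Let $A=\bC^2/\Gamma$ be a complex torus with an automorphism
\[ g(z_1,z_2)=(uz_1,u^{-1}z_2),\qquad |u|>1. \]
It induces an automorphism $f_0$ of the minimal resolution $X_0$ of $A/\pm1$, which we call a \textit{Kummer automorphism}. We have $\lambda(f_0)=|u|^2$. Let $B$ be the fixed locus of $f_0$ in the Kuranishi space of the K3 surface $X_0$. It carries a holomorphic family $(X_t,f_t)_{t\in B}$ of automorphisms preserving the holomorphic $2$-forms. The local Torelli theorem identifies $B$ with an open subset of the period domain of the invariant lattice $T\subset H^2(X_0,\bZ)$. Every $X_t$ is projective, since $T^\perp$ contains a class of positive square.

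\begin{thmintro}\label{th:A}
Let $f_0$ be a Kummer automorphism. If $B$ is sufficiently small, then $f_t$ is topologically rigid for all $t$ in a residual subset of $B$ of full Lebesgue measure.
\end{thmintro}

Take $A=C\times C$ and $g=\left(\begin{smallmatrix}1&2\\2k&4k+1\end{smallmatrix}\right)$ with $k\geq1$. Then $g$ fixes all $2$-torsion points, so $T$ has rank $4+16=20$. Thus $\dim B=18$, and $X_t$ has Picard number $2$ outside countably many hypersurfaces. We obtain the following.

\begin{corollary}\label{cor:rank2}
Let $\alpha\geq6$ and $\alpha\equiv2 \bmod 4$. There is an $18$-dimensional family of automorphisms of projective K3 surfaces with $\lambda+\lambda^{-1}=\alpha^2-2$ in which almost every member has Picard number $2$ and is topologically rigid.
\end{corollary}

Our second theorem involves neither perturbation nor genericity. Recall that if $X$ is a K3 surface and $\lambda(f)>1$, every irreducible periodic curve is smooth and rational.

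\begin{thmintro}\label{th:B}
Let $f$ be an automorphism of a projective K3 surface with $\lambda(f)>1$. Suppose that some irreducible periodic curve contains a saddle periodic point and meets no other periodic curve. Then $f$ is topologically rigid. In particular, every Kummer automorphism is topologically rigid.
\end{thmintro}

The earlier rigidity theorems known to us assume more than a topological conjugacy. S.~Cantat and C.~Dupont \cite{CantatDupont} characterize Kummer examples by the absolute continuity of $\mu_f$. D.~Damjanovi\'c, A.~Wilkinson, C.~Wu and D.~Xu \cite{DWWX} show that a bi-Lipschitz homeomorphism commuting with a Kummer automorphism is holomorphic or antiholomorphic. For H\'enon maps there are results on conjugacies that preserve the foliations of the escaping sets \cite{LyubichRobertson}, on real analytic conjugacies \cite{CD24}, and on multipliers \cite{CD26}.

To prove Theorem \ref{th:A}, we show that smoothing a node of $A/\pm1$ always creates tangencies between stable and unstable manifolds. After rescaling, a near tangency becomes a double cover of $\bC^2$. Its branch curve is both topological and holomorphic, and this forces $h$ to be conformal along the invariant manifolds. We then show that such a conjugacy is algebraic on $\supp\mu_f$.

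Several of the ideas have classical sources. J.~Palis \cite{Palis} and W.~de~Melo \cite{deMelo} discovered that tangencies and saddle connections constrain conjugacies. Rigidity through a nondiscrete group is the mechanism of Ilyashenko's theorem on foliations \cite{IY}. Robust tangencies are due to S.~Newhouse, and in complex dimension two to G.~Buzzard \cite{Buzzard}. Ours come from hyperbolic sets containing paths, as in \cite{Hancock}; compare \cite{Asaoka}. The last step combines an extension argument in the spirit of \cite{Journe,Siciak} with the Siegel--Andreotti method \cite{Andreotti}.

\begin{remark}
By the local Torelli theorem, a topologically rigid $f_t$ is conjugate to at most countably many members of the family. Hence no $f_t$ in Theorem \ref{th:A} is structurally stable in the family. We do not know whether the exceptional set in that theorem is empty, or whether all K3 automorphisms of positive entropy are topologically rigid.
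\end{remark}

\begin{remark}
In Corollary \ref{cor:rank2} one may allow $X'$ to be any compact complex surface. Indeed, a surface homeomorphic to a K3 surface and carrying an automorphism of positive entropy is a K3 surface, by Cantat's classification \cite{Cantat2014}. It is projective when the dynamical degree is quadratic.
\end{remark}

\section{Saddles and currents}\label{sec:prelim}
This section collects the facts from hyperbolic dynamics and pluripotential theory that we need. Convergence of maps is always locally uniform, and the maps may be defined on domains exhausting that of the limit. We regard a holomorphic family $(X_t,f_t)_{t\in B}$ as a fibrewise automorphism $F$ of its total space $\cX$; the base may be a point. Every statement has a counterpart for the inverse map.

\paragraph{Saddles}
Let $q(t)$ be a saddle fixed point with expanding eigenvalue $u(t)$. Its unstable manifold has injective parametrizations $\varphi_t:\bC\to W^u(q(t))$, holomorphic in $t$, with $f_t\varphi_t(z)=\varphi_t(u(t)z)$. The stable manifolds form an immersed hypersurface $\Sigma\subset\cX$.

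\begin{lemma}\label{lem:saddle}
Near any compact disc in $W^s(q(t_0))$, the corresponding sheet of $\Sigma$ has a reduced equation $w$ with the following property. If $x_j\in X_{t_j}$ converges to a point of this disc, $n_j\to\infty$, and $u(t_j)^{n_j}w(x_j)\to z$, then $F^{n_j}(x_j)\to\varphi_{t_0}(z)$.
\end{lemma}
\begin{proof}
Choose coordinates in which the local invariant manifolds are the axes, with their linear parameters:
\begin{equation}\label{eq:chart}
F(x,y,t)=\bigl(u(t)x(1+ya),\ \sigma(t)y(1+xb),\ t\bigr),
\end{equation}
where $a,b$ are holomorphic and $|\sigma|<1$. Along an orbit segment in a small polydisc, $y_k$ decays geometrically and
\[ x_n=u(t)^nx_0\prod_{k<n}\bigl(1+y_ka(x_k,y_k,t)\bigr). \]
The products have modulus between $1/2$ and $2$, so the orbit does stay in the polydisc up to time $n$ if $y_0$ and $u(t)^nx_0$ are small. As $n\to\infty$ and $x_0\to0$, the product tends to a holomorphic function $\Pi(y_0,t)$ by dominated convergence. Thus $w=x\Pi(y,t)$ works near $q(t_0)$ for small $z$. Composing with fixed iterates of $F$ gives the general case.
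\end{proof}

We call such an equation \textit{normalized}. The property determines $dw$ along $\Sigma$, and implies $F^*dw=u\,dw$ there.

\paragraph{Hyperbolic sets}
A compact invariant hyperbolic set $\Lambda$ of saddle type has a continuation $\Lambda_t$ for nearby parameters, given by a holomorphic motion \cite{Jonsson}. Its stable and unstable leaves are biholomorphic to $\bC$. Compact pieces of them depend holomorphically on $t$ and continuously on the point of $\Lambda$. In particular, a piece of a stable leaf continues to a smooth hypersurface in $\cX$.

\begin{lemma}\label{lem:zoom}
Let $x$ lie on a stable leaf of $\Lambda_{t_0}$, and let $w$ be a reduced equation at $x$ of its continuation $\Sigma$. Let $\rho_j>0$ tend to $0$. After passing to a subsequence, there are integers $n_j$, a point $a\in\Lambda_{t_0}$ and a biholomorphism $\varphi:\bC\to W^u(a)$ such that $F^{n_j}(x_j)\to\varphi(z)$ whenever $\operatorname{dist}(x_j,x)=O(\rho_j^{1/2})$ and $w(x_j)/\rho_j\to z$.
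\end{lemma}
\begin{proof}
Take coordinates $(y,w)\in\Sigma\times\bC$ near $x$ such that the discs $\gamma_y(w)=(y,w)$ lie in fibres. Let $n_j$ be the first time at which $\|(F^{n}\gamma_x)'(0)\|\geq1/\rho_j$. Then $n_j\to\infty$ and $n_j=O(|\log\rho_j|)$. We may assume that $F^{n_j}(x)\to a$ and that $\rho_j(F^{n_j}\gamma_x)'(0)$ tends to a nonzero unstable vector $\xi$. Choose $\varphi$ with $\varphi(0)=a$ and $\varphi'(0)=\xi$.

The maps $F^n|_\Sigma$ are equicontinuous near $x$, and the direction of $(F^n\gamma_y)'(0)$ approaches the unstable one. Let $\pi$ be a holomorphic function near $a$ with $d\pi(\xi)\neq0$. Then $\kappa_j(y)=(\pi F^{n_j}\gamma_y)'(0)$ is holomorphic and nowhere zero on a fixed neighbourhood of $x$ in $\Sigma$, and $\log|\kappa_j|=O(n_j)$. Hence $d\log\kappa_j=O(n_j)$ near $x$. Writing $x_j=(y_j,w_j)$, we get $\kappa_j(y_j)/\kappa_j(x)\to1$. Thus $F^{n_j}(y_j)\to a$ and $\rho_j(F^{n_j}\gamma_{y_j})'(0)\to\xi$.

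By the inclination lemma, there are univalent functions $k_j$ on discs exhausting $\bC$ such that $k_j(0)=0$ and $F^{n_j}\gamma_{y_j}k_j\to\varphi$. Comparing derivatives gives $k_j'(0)/\rho_j\to1$. By Koebe's theorem $k_j/\rho_j\to\id$, and the assertion follows.
\end{proof}

\paragraph{Green currents}
Let $f$ be an automorphism of a projective surface with $\lambda=\lambda(f)>1$, and write $\mu=\mu_f$.

\begin{theorem}\label{th:currents}
\begin{enumerate}
\item[\textup{(i)}] There are closed positive currents $T^\pm$ with H\"older potentials such that $f^*T^\pm=\lambda^{\pm1}T^\pm$ and $\mu=T^+\wedge T^-$. The measure $\mu$ is mixing and hyperbolic, and gives no mass to curves. For a K\"ahler form $\omega$, the forms $\lambda^{-n}f^{n*}\omega$ $(n\geq0)$ have uniformly bounded local potentials.
\item[\textup{(ii)}] Every set of positive $\mu$-measure contains a compact set $P$ of positive measure, lying in a bidisc, with the following properties. The local unstable manifolds of the points of $P$ form a compact family $\cD$ of disjoint horizontal graphs, called plaques. The intrinsic diameter of $f^{-n}(D)$ tends to $0$ uniformly for $D\in\cD$. There is a finite measure $\nu$ on $\cD$ such that $S=\int[D]\,d\nu(D)$ satisfies $S\leq T^-$ and $\mu|_P=(T^+\wedge S)|_P$.
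\item[\textup{(iii)}] Let $q$ be a saddle periodic point with $W^u(q)$ Zariski dense. For $\mu$-almost every $x$, the manifold $W^u(q)$ has a transverse intersection with $W^s(x)$, and every compact disc in $W^u(x)$ is a limit of holomorphic discs in $W^u(q)$.
\end{enumerate}
\end{theorem}
\begin{proof}
For (i), see \cite{Cantat2001,Cantat2014,DinhSibony}. Assertion (ii) is the structure of Pesin boxes. This and the first part of (iii) are due to Bedford, Lyubich and Smillie for H\'enon maps \cite[\S\S8--9]{BLS}; for projective surfaces see \cite{CantatDupont} and \cite{Cantat2001,Dujardin}. The second part of (iii) follows from the first by the inclination lemma along the returns of $f^{-n}(x)$ to a Pesin set.
\end{proof}

By Katok's theorem \cite{Katok}, $f$ has a saddle periodic point with a transverse homoclinic point. Both invariant manifolds of such a saddle are Zariski dense, by the inclination lemma.

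\section{Conjugacies}\label{sec:conj}
Throughout this section, $f$ is an automorphism of a projective K3 surface $X$ with $\lambda=\lambda(f)>1$, and $h:X\to X'$ is a homeomorphism conjugating $f$ to an automorphism $f'$ of a projective surface. Thus $\lambda(f')=\lambda$ and $h_*\mu=\mu_{f'}$.

Since $\supp\mu$ is Zariski dense, $f$ is topologically rigid as soon as an iterate is. We therefore pass to iterates freely. In particular we assume that $f$ preserves the holomorphic $2$-form, which it multiplies by a root of unity in any case. We may also replace $X'$ by its complex conjugate.

\begin{lemma}\label{lem:image}
If $p$ is a saddle fixed point of $f$, then $p'=h(p)$ is a saddle of $f'$.
\end{lemma}
\begin{proof}
(Compare \cite{BedfordDujardin}.) The point $p'$ is neither a sink nor a source, so it suffices to exclude eigenvalues of modulus $1$. Take a chart centred at $p'$ and a small closed ball $N$ in which $p'$ is the only complete orbit. For small $\epsilon\in\bC$, no complete orbit of $g_\epsilon=(1+\epsilon)f'$ in $N$ touches $\partial N$. For each $n$, the fixed points of $g_\epsilon^n$ with orbit in $N$ then form a compact analytic set, hence a finite set, and their total multiplicity is independent of $\epsilon$. It equals $1$, by the topological invariance of the fixed point index. If $f'$ had an eigenvalue of modulus $1$ at $p'$, some $g_\epsilon$ would have an $n$th root of unity as an eigenvalue. Then $p'$ alone would have multiplicity at least $2$, a contradiction.
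\end{proof}

Let $\varphi^u,\varphi^s$ parametrize the invariant manifolds of $p$, and $\varphi'^u,\varphi'^s$ those of $p'$. There are homeomorphisms $h^u,h^s$ of $\bC$ fixing $0$ such that $h\varphi^u=\varphi'^uh^u$ and $h\varphi^s=\varphi'^sh^s$. If $u^{\pm1}$ are the eigenvalues at $p$, with $|u|>1$, then each of $h^u,h^s$ conjugates $z\mapsto uz$ to a linear map.

\subsection{Conjugacies that are holomorphic along leaves}

\begin{proposition}\label{prop:algebraic}
Suppose that $h$ is holomorphic along $W^u(x)$ and $W^s(x)$ for $\mu$-almost every $x$. Then $h$ agrees on $\supp\mu$ with an isomorphism $X\to X'$.
\end{proposition}
\begin{proof}
Put $Y=X\times X'$ and $G=f\times f'$. If $h$ is holomorphic on a disc $D\subset X$, we write $\widehat D\subset Y$ for the graph of $h|_D$. Take a saddle fixed point $p$ with a transverse homoclinic point, and use the coordinates \eqref{eq:chart} on a unit bidisc $\Delta$ such that $h(\Delta)$ lies in a bounded chart.

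Almost every unstable manifold crosses $W^s(p)$ transversally. Iterating backwards and using recurrence, we find such crossings on plaques. So we can choose $P$ in Theorem \ref{th:currents}(ii) such that $h$ is holomorphic on every plaque $D$, and a fixed small disc in $W^s(p)$ meets each $D$ once, transversally, at a point $\varphi^s(e(D))$.

\textit{Step 1: a closed current on $Y$.}
Let $0\leq\chi\leq1$ be a cutoff function on the bidisc containing $P$, equal to $1$ near $P$. Put
\[ R_n=\lambda^{-n}G^n_*\int\chi[\widehat D]\,d\nu(D). \]
By Theorem \ref{th:currents}(i) for $f$ and $f'$, the image under $G^n$ of the part of $\widehat D$ over $\supp\chi$ has area $O(\lambda^n)$, uniformly in $D$. Thus $R_n$ has bounded mass, and $dR_n$ has mass $O(\lambda^{-n/2})$ by the Cauchy--Schwarz inequality. A subsequence converges to a closed positive current $R$. The projection of $R_n$ to $X$ is at most $T^-$.

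For $D\in\cD$, let $\cD_n(D)$ be the set of plaques meeting $f^n(D\cap P)\cap P$. For large $n$ they all lie in $f^n(D\cap\{\chi=1\})$. So the measure
\[ m_n=\lambda^{-n}\int\sum_{D'\in\cD_n(D)}\delta_{D'}\,d\nu(D) \]
satisfies $\int[\widehat D]\,dm_n\leq R_n$. The masses of $T^+\wedge[D]$ on $P$ are bounded by a constant $C$, and $f^*T^+=\lambda T^+$. It follows that $m_n(\cD)\geq C^{-1}\mu(P\cap f^{-n}P)$. By mixing, a further subsequence of $m_n$ has a nonzero limit. Normalizing it and rescaling $R$, we obtain a probability measure $m$ on $\cD$ with
\begin{equation}\label{eq:dominate}
\int[\widehat D]\,dm\leq R,\qquad \int[D]\,dm\leq CT^-.
\end{equation}
Since $T^-$ has H\"older potentials, slicing the second inequality by $W^s(p)$ shows that $e_*m$ gives mass $O(\delta^{2\kappa})$ to discs of radius $\delta$, for some $\kappa>0$. Hence
\begin{equation}\label{eq:frostman}
\sup_{z\in\bC}\int|e(D)-z|^{-\kappa}\,dm(D)<\infty.
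\end{equation}
Choose plaques $D_1,D_2,\dots$ independently with law $m$. By \eqref{eq:frostman} and Markov's inequality, each of the inequalities
\begin{equation}\label{eq:separated}
\prod_{l\leq N,\ l\neq i}|e(D_i)-e(D_l)|\geq c^N\qquad(1\leq i\leq N)
\end{equation}
fails with probability at most $(Cc^\kappa)^N$. For small $c>0$ these probabilities have sum less than $1$. We fix a sequence satisfying all of them.

\textit{Step 2: graphs near $p$.}
For large $k$, each $f^k(D)$ contains a graph $y=\psi_D(x)$ over $|x|<1$ with $|\psi_D|<1/2$ and $\psi_D(0)=u^{-k}e(D)$. These graphs are pairwise disjoint, and each is equal to or disjoint from the axis $y=0$. Applying the same construction to $f^{-1}$ gives vertical graphs, a measure $m'$ and a current $R'$. Put $r=C_0|u|^{-k}$, with $C_0$ such that all these graphs cross the axes within distance $r$ of $p$.

Let $\epsilon=1/25$. Harnack's inequality for $-\log|\psi_D|$ and $-\log|\psi_D-\psi_{D'}|$ gives, for $|x|\leq\epsilon$,
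\begin{equation}\label{eq:harnack}
|\psi_D(x)|\leq r^{0.9},\qquad |\psi_D(x)-\psi_{D'}(x)|\geq|\psi_D(0)-\psi_{D'}(0)|^{1.1}.
\end{equation}
The same holds for vertical graphs. For small $r$, every horizontal graph meets every vertical one exactly once in $\{|x|,|y|<\epsilon\}$, transversally. Put $\rho=r^{2/3}$ and $\Delta'=\{|x|,|y|<2\rho\}$. Until we fix $k$ in Step 4, constants do not depend on $k$.

\textit{Step 3: a holomorphic extension.}
We claim that for small $r$ there is a holomorphic map $H:\Delta'\to X'$ equal to $h$ on all the graphs. Let $y=\psi_i(x)$ and $x=\theta_i(y)$ be the graphs of the two chosen sequences, and put
\[ P_N=\prod_{i\leq N}(y-\psi_i(x)),\qquad Q_N=\prod_{i\leq N}(x-\theta_i(y)). \]
Regard $h$ as $\bC^2$-valued, with $h(p)=0$. Lagrange interpolation in $y$ gives a holomorphic map $A_N$ on $\{|x|,|y|<\epsilon\}$ equal to $h$ on $\{P_N=0\}$. Interpolation in $x$ gives $B_N$ equal to $h$ on $\{Q_N=0\}$. By \eqref{eq:separated} and \eqref{eq:harnack}, both are bounded by $C^Nr^{-1.1(N-1)}$.

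Consider the Laurent series of $K=(A_N-B_N)/(P_NQ_N)$ on $\epsilon/2<|x|,|y|<\epsilon$. It has no term in which both exponents are negative. Indeed, for $a,b\geq0$ the integral of $x^ay^bK$ over $|y|=3\epsilon/4$ is
\[ 2\pi\sqrt{-1}\sum_{i\leq N}\frac{x^ay^b(A_N-B_N)}{Q_N\,\partial_yP_N}\bigg|_{y=\psi_i(x)}. \]
This is holomorphic on $|x|<\epsilon$, because $A_N=B_N$ at the transverse crossings. So its integral over $|x|=3\epsilon/4$ vanishes.

Thus $K=K_1+K_2$, where $K_1$ has no negative power of $y$ and $K_2$ has no negative power of $x$. The maps $A_N-P_NQ_NK_1$ and $B_N+P_NQ_NK_2$ agree on their common domain. By Hartogs' theorem they extend to a holomorphic map $H_N$ on $\{|x|,|y|<\epsilon\}$, which equals $h$ on $\{P_NQ_N=0\}$. By the maximum principle, $|H_N|\leq C^Nr^{-1.1(N-1)}$ for $|x|,|y|\leq3\epsilon/4$.

The difference $H_{N+1}-H_N$ is divisible by $P_NQ_N$. The maximum principle for the quotient gives, on $\Delta'$,
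\[ |H_{N+1}-H_N|\leq C^Nr^{-1.1N}(3\rho)^{2N}=(9Cr^{4/3-1.1})^N. \]
For small $r$ the maps $H_N$ therefore converge on $\Delta'$. The limit $H$ is uniformly close to $h(p)$, so it takes values in the chart. It equals $h$ on the chosen graphs. Every other graph meets infinitely many of these at distinct points of a compact set, so $H=h$ on it as well. This proves the claim.

\textit{Step 4: a bound on vanishing orders.}
Let $U(x,y)=\int\log|y-\psi_D(x)|\,dm(D)$. Define $U'$ similarly from the vertical graphs, and put $W=U+U'$. Then $W(p)\leq2\log r$. If $\psi_{D_0}(x)$ is the value nearest to $y$, then $|y-\psi_D(x)|\geq|\psi_{D_0}(x)-\psi_D(x)|/2$. So \eqref{eq:frostman} and \eqref{eq:harnack} give $U,U'\geq1.1\log r-C$. On the shell $\rho\leq\max(|x|,|y|)<2\rho$ we get
\[ W\geq(2/3+1.1)\log r-C. \]
We now fix $k$ so large that this bound exceeds $W(p)$. For suitable $b\in\bR$ and $\delta>0$, the plurisubharmonic function $\max\{W,\,b+\delta(|x|^2+|y|^2)\}$ equals $W$ on the shell and equals its second argument near $p$. By Stokes' theorem and Lelong's lower bound for area, every nonzero holomorphic function $s$ on $\Delta'$ satisfies
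\begin{equation}\label{eq:order}
\ord_ps\leq C\int_{\Delta'}[s=0]\wedge dd^cW.
\end{equation}
The measures $m,m'$ have no atoms. So the integral is the mean number of zeros of $s$ on the horizontal graphs plus the mean number on the vertical ones.

Let $L$ be very ample on $Y$, and let $\sigma\in H^0(Y,L^d)$ be such that $s=(\id,H)^*\sigma$ is nonzero. For almost every section $\sigma'$, the product $G^k_*(R+R')\wedge[\sigma'=0]$ is a well-defined positive measure. Its mass is cohomological, and is at most $Cd$. By \eqref{eq:dominate}, it bounds the two mean numbers of zeros of $(\id,H)^*\sigma'$. Letting $\sigma'\to\sigma$ and using Hurwitz's theorem and Fatou's lemma, we get the same bound for $s$. Hence $\ord_ps\leq Cd$ by \eqref{eq:order}.

\textit{Step 5: the Zariski closure.}
Let $Z\subset Y$ be the Zariski closure of the graph of $H$. It is irreducible. By Step 4, the restrictions of sections of $L^d$ to $Z$ form a space of dimension $O(d^2)$. So $Z$ is a surface.

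It contains $G^k(\widehat D)$ for every plaque $D$. The discs $f^{k+1}(D)$ also contain horizontal graphs bounded by $r^{0.9}$, and $H=h$ on them by the last argument of Step 3. Their lifts lie in $G(Z)$ and are Zariski dense in $Z$. Thus $G(Z)=Z$. The closed invariant set $\{x\mid(x,h(x))\in Z\}$ contains $P$, so by ergodicity it contains $\supp\mu$.

The projection $\pi:Z\to X$ is dominant. So is $Z\to X'$, since a curve cannot contain the uncountably many disjoint discs $h(D)$. Let $\widetilde Z$ be the minimal resolution of the normalization of $Z$. Then $G$ lifts to an automorphism of $\widetilde Z$ of dynamical degree $\lambda$. As $\mu$ gives no mass to curves, both $(\id,h)_*\mu$ and $\pi^*\mu/\deg\pi$ define invariant probability measures on $\widetilde Z$. They project to $\mu$, so they have maximal entropy and must coincide. The first is carried by a set that meets each fibre of $\pi$ at most once. Hence $\deg\pi=1$. The same argument applies to $Z\to X'$.

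Thus $Z$ is the graph of a birational map. Since $X$ is a K3 surface and $b_2(X')=b_2(X)$, this map is an isomorphism.
\end{proof}

\subsection{Folds}
We make two remarks on transporting limits from $X$ to $X'$. First, let $\varphi'$ parametrize an invariant manifold of a saddle of $f'$. Near the image of any compact disc there is a holomorphic function $\pi$ with $\pi\varphi'=\id$ on that disc: compose a coordinate in \eqref{eq:chart} with an iterate of $f'$ and rescale. We call $\pi$ a \textit{retraction}.

Second, let $\Psi_j$ be injective holomorphic maps from a neighbourhood of a closed $4$-cell $K\subset\bC^2$ to $X$. Let $\Theta_j$ be holomorphic maps to $\bC^2$ defined near $h\Psi_j(K)$, and suppose that $\Theta_jh\Psi_j\to\Theta$ on $K$. If $z\notin\Theta(\partial K)$, then for large $j$ and all $z'$ near $z$,
\begin{equation}\label{eq:degree}
\#\bigl(\Theta_j^{-1}(z')\cap h\Psi_j(K)\bigr)=|\deg(\Theta,K,z)|,
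\end{equation}
counting multiplicities. Indeed, the fibre is a compact analytic subset of a cell in a projective surface, so it is finite. Then \eqref{eq:degree} follows from the stability of the topological degree.

\begin{lemma}\label{lem:beltrami}
Suppose that $\varphi^u(a_j+b_j\zeta)\to\varphi^u(Q(\zeta))$ on $\bC^*$ for a holomorphic function $Q$. Suppose also that, for some $b_j'\in\bC^*$, the maps $(h^u(a_j+b_j\zeta)-h^u(a_j))/b_j'$ converge to an invertible $\bR$-linear map $L$. Then $h^uQL^{-1}$ is holomorphic on $\bC^*$.
\end{lemma}
\begin{proof}
Applying $h$, we see that the holomorphic maps $\eta\mapsto\varphi'^u(h^u(a_j)+b_j'\eta)$ converge to $\varphi'^uh^uQL^{-1}$. The assertion follows since $\varphi'^u$ is an immersion.
\end{proof}

Let $v\in\bC$. We say that a saddle fixed point $p$ has a \textit{fold at $v$} if there are $c\in\bC^*$, integers $m_j,n_j$, and injective holomorphic maps $\Psi_j$ into $X$ such that
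\begin{equation}\label{eq:fold}
f^{-m_j}\Psi_j(\zeta,s)\to\varphi^s(s),\qquad f^{n_j}\Psi_j(\zeta,s)\to\varphi^u(\zeta^2+cs+v)\qquad\text{on }\bC^2.
\end{equation}

\begin{lemma}\label{lem:affine}
If \eqref{eq:fold} holds, then $h^u(cs+v)=V(h^s(s))$ for a complex affine map $V$.
\end{lemma}
\begin{proof}
The formula defines a homeomorphism $V$ of $\bC$, and it suffices to show that $V$ is holomorphic. The map
\[ \Theta(\zeta,s)=\bigl(h^s(s),\,h^u(\zeta^2+cs+v)\bigr) \]
is topologically a double cover of $\bC^2$ branched along the graph of $V$. Take discs $D_1,D_2$ with $V(\overline{D_1})\subset D_2$, and put $D=D_1\times D_2$. Let $K$ be a ball containing $\Theta^{-1}(\overline D)$ in its interior. With suitable retractions, put $\Theta_j=(\pi^sf'^{-m_j},\pi^uf'^{n_j})$. Then $\Theta_jh\Psi_j\to\Theta$ on $K$. By \eqref{eq:degree}, the part of $h\Psi_j(K)$ over $D$ is a holomorphic double cover of $D$ for large $j$. Let $C_j\subset D$ be its branch locus, an analytic curve.

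A small ball disjoint from the graph of $V$ has two disjoint cells as its preimage under $\Theta$. By \eqref{eq:degree} for each cell, $C_j$ eventually misses a neighbourhood of the centre of the ball. Thus $C_j$ lies in arbitrarily small neighbourhoods of the graph. Moreover $C_j\neq\emptyset$ for large $j$. Otherwise the cover would be trivial, whereas the two cells are joined by a path in $\Theta^{-1}(D)$ whose image under $h\Psi_j$ lies over $D$.

It follows that $C_j\to D_1$ is proper and surjective. The mean of the second coordinates of its fibres is a holomorphic function on $D_1$, and these functions converge to $V$.
\end{proof}

\begin{proposition}\label{prop:criterion}
Suppose that a saddle fixed point $p$ of $f$ has a transverse homoclinic point and has folds at $1$ and $\sqrt{-1}$. Then $f$ is topologically rigid.
\end{proposition}
\begin{proof}
We may assume that $h^u$ preserves orientation. Let $v\in\{1,\sqrt{-1}\}$. By Lemma \ref{lem:affine}, $h^u$ conjugates $z\mapsto v+(z-v)/u$ to an affine map. It does the same for $z\mapsto uz$, and hence for their composition, which is the translation by $(u-1)v$. The conjugate has no fixed point, so it is a translation.

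The translations that $h^u$ conjugates to translations form a closed subgroup of $\bC$. It contains $u^{-n}(u-1)\bZ[\sqrt{-1}]$ for all $n$, so it is all of $\bC$. Therefore $h^u$ is additive, and $h^u(z)=a(z+b\bar z)$ with $a\neq0$ and $|b|<1$.

We show that $b=0$. By the first limit in \eqref{eq:fold}, there are holomorphic functions $s_j(\zeta)\to0$ such that $f^{-m_j}\Psi_j(\zeta,s_j(\zeta))$ lies in the local unstable manifold of $p$. The second limit then gives univalent functions $k_j$ with $\varphi^u(k_j(\zeta))\to\varphi^u(\zeta^2+v)$ on $\bC$. Put $a_j=k_j(0)$ and $b_j=k_j'(0)$. Koebe's theorem gives $(k_j-a_j)/b_j\to\id$, and so $\varphi^u(a_j+b_j\zeta)\to\varphi^u(\zeta^2+v)$.

Lemma \ref{lem:beltrami} applies along a subsequence, with $b_j'=|b_j|$. Hence $\zeta\mapsto h^u(\zeta^2+v)$ has constant Beltrami coefficient. This coefficient is $b\bar\zeta/\zeta$, so $b=0$.

Thus $h^u$ is holomorphic, and so is $h^s$ by Lemma \ref{lem:affine}. By Theorem \ref{th:currents}(iii) and the continuity of $h$, Proposition \ref{prop:algebraic} applies.
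\end{proof}

\section{Proof of the main theorems}

\subsection{Proof of Theorem \ref{th:A}}
Replacing the family by an iterate, we may assume that $|u|\geq4$ and that $g$ has a fixed point $p=(p_1,p_2)$ outside the set $A[2]$ of $2$-torsion points. We also write $p$ for its image in $X_0$. We begin by constructing a hyperbolic set that contains paths.

\begin{lemma}\label{lem:path}
Every path $\gamma_*$ in $\bC$ is a uniform limit of paths $\gamma$ such that the full $g$-orbit of the path $(\gamma,p_2)$ stays at positive distance from $A[2]$.
\end{lemma}
\begin{proof}
Use the maximum norm on $\bC^2$, and let $\delta>0$ be small. The $2\delta$-neighbourhood of $\frac12\Gamma$ meets each horizontal line in disjoint discs of radius $2\delta$. A path in such a line can be pushed off these discs by moving each point at most $3\delta$: first avoid the centres, and then project radially.

Starting with $\gamma_{-1}=\gamma_*$, apply this operation to $g^n(\gamma_{n-1},p_2)$ and pull back by $g^n$ to define $\gamma_n$. Then $|\gamma_n-\gamma_{n-1}|\leq3\delta|u|^{-n}$. The limit $\gamma$ satisfies $|\gamma-\gamma_*|\leq4\delta$ and $|u|^n|\gamma-\gamma_n|\leq\delta$. So the forward orbit of $(\gamma,p_2)$ stays at distance at least $\delta$ from $A[2]$. The backward orbit lies in a compact part of $W^u(p)$, which contains no periodic point other than $p$.
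\end{proof}

Put $M=4\log|u|+10$. Apply the lemma to the path $a\mapsto e^{a/2}$, and its counterpart for $g^{-1}$ to $b\mapsto e^{\sqrt{-1}\,b/2}$, where $a,b\in[-M,M]$. We obtain paths $(\gamma_1(a),p_2)$ and $(p_1,\gamma_2(b))$ such that $x(a)=\gamma_1(a)^2$ and $y(b)=\gamma_2(b)^2$ have continuous logarithms satisfying
\begin{equation}\label{eq:paths}
|\log x(a)-a|\leq1,\qquad|\log y(b)-\sqrt{-1}\,b|\leq1.
\end{equation}
Let $\Lambda\subset X_0$ be the image of the closure of their orbits. It contains $p$ and avoids the exceptional curves, so it is hyperbolic. Its leaves are images of horizontal and vertical lines that avoid $A[2]$.

Every unstable leaf of $\Lambda$ crosses $W^s(p)$ transversally, every stable leaf crosses $W^u(p)$ transversally, and $p$ has transverse homoclinic points. By compactness, these properties persist for $\Lambda_t$ and $p(t)$ when $B$ is small.

We call $t_0\in B$ a \textit{tangency parameter} if a stable and an unstable leaf of $\Lambda_{t_0}$ have a quadratic tangency that unfolds with nonzero speed. This means that there are local coordinates $(\zeta,s,t)$ on $\cX$ in which the continuations of the unstable and stable leaves are $\{s=0\}$ and $\{w=0\}$, with
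\begin{equation}\label{eq:tangency}
w(\rho^{1/2}\zeta,\rho s,t_0+\rho\tau)=\rho\bigl(\zeta^2+cs+\ell(\tau)\bigr)+o(\rho)\qquad(\rho\to0),
\end{equation}
where $c\neq0$ and $\ell$ is a nonzero linear form.

Let $E\subset X_0$ be the exceptional curve over $0\in A$. Let $\Omega_t$ be a holomorphic family of $2$-forms with $\Omega_0=dz_1\wedge dz_2$. Since $[E]\in T$ and $E^2\neq0$, the period $t_1=\int_{[E]}\Omega_t$ has nonzero differential at $0$. We complete it to coordinates $t=(t_1,t')$ on $B$.

\begin{proposition}\label{prop:tangency}
Every sufficiently small $t$ with $t_1\neq0$ is a tangency parameter.
\end{proposition}
\begin{proof}
Near $E$ we have the functions $x=z_1^2$, $y=z_2^2$ and $\zeta=z_2/z_1$. They satisfy
\[ y=\zeta^2x,\qquad f_0(x,\zeta)=(u^2x,u^{-2}\zeta),\qquad\Omega_0=\tfrac12\,dx\wedge d\zeta. \]
There are two saddles on $E$, namely $q_+$ at $\zeta=0$ and $q_-$ at $\zeta=\infty$. Both $W^s(q_+)$ and $W^u(q_-)$ lie in $E$. Let $\varphi_+$ parametrize $W^u(q_+)$ by $x$, and let $\varphi_-$ parametrize $W^s(q_-)$ by $y$.

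Fix a large compact annulus in $E\setminus\{q_\pm\}$. Near it, let $w_+$ and $w_-$ be normalized equations of the continuations of $W^s(q_+)$ and $W^u(q_-)$. Extend $\zeta$ so that $(w_+,\zeta,t)$ are coordinates. On $X_0$ we have $dw_+=dx$ and $dw_-=dy$ along $E$.

When $t_1=0$, the curve $E$ deforms to $X_t$. The deformed curve is invariant, being the only curve in its class, so the two separatrices still coincide. Hence
\begin{equation}\label{eq:split}
w_-=w_+\bigl(\zeta^2+o(1)\bigr)+t_1\bigl(N(\zeta)+o(1)\bigr)\qquad\text{as }(w_+,t)\to0,
\end{equation}
for a holomorphic function $N$.

The first order displacement between the separatrices is the normal field $-N(\zeta)\zeta^{-2}\partial_x$. It is defined on all of $E\setminus\{q_\pm\}$ and is invariant under $f_0$. Its Laurent expansion shows that $N(\zeta)=\kappa\zeta$ for a constant $\kappa$. For $t=(t_1,0)$, represent $[E]$ by a disc in $W^s(q_+(t))$, a disc in $W^u(q_-(t))$, and a thin cylinder over $|\zeta|=1$ joining their boundaries. The form $\Omega_t$ vanishes on the two discs, so
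\[ t_1=\pm\frac{\kappa t_1}{2}\oint\frac{d\zeta}{\zeta}+o(t_1). \]
Thus $\kappa\neq0$. We rescale $t_1$ so that $N(\zeta)=\zeta$.

It suffices to show that every sequence $(\epsilon_j,t_j')\to0$ with $\epsilon_j\neq0$ contains a tangency parameter. Let $u_+(t)$ be the expanding eigenvalue of $f_t$ at $q_+(t)$, and $u_-(t)$ that of $f_t^{-1}$ at $q_-(t)$. Passing to a subsequence, choose $n_j,m_j=O(|\log|\epsilon_j||)$ such that
\[ \epsilon_ju_+(\epsilon_j,t_j')^{n_j}\to\alpha,\qquad\epsilon_ju_-(\epsilon_j,t_j')^{m_j}\to\beta,\qquad1\leq|\alpha|,|\beta|\leq|u|^2. \]
Since $n_j\epsilon_j,m_j\epsilon_j\to0$, the limits are unchanged if $u_\pm$ are evaluated at $(\epsilon_j\tau,t_j')$ with $\tau$ bounded. Let $\Phi_j(\xi,\zeta,\tau)$ be the point with coordinates $w_+=\epsilon_j\xi$, $\zeta$, and $t=(\epsilon_j\tau,t_j')$. Lemma \ref{lem:saddle} and \eqref{eq:split} give
\[ F^{n_j}\Phi_j\to\varphi_+(\alpha\xi),\qquad F^{-m_j}\Phi_j\to\varphi_-\bigl(\beta(\zeta^2\xi+\tau\zeta)\bigr). \]

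A stable leaf of $\Lambda$ crosses $W^u(q_+)$ transversally at $\varphi_+(x(a))$, and an unstable leaf crosses $W^s(q_-)$ transversally at $\varphi_-(y(b))$. Pull their continuations back by the two maps above. We obtain graphs of $\xi$ over $(\zeta,\tau)$, continuous in $a$ and $b$, which converge uniformly to
\[ \xi=\frac{x(a)}{\alpha}\qquad\text{and}\qquad\xi=\frac{y(b)}{\beta\zeta^2}-\frac{\tau}{\zeta}. \]
For $\tau$ near $1$, the difference of these two functions of $\zeta$ has a nondegenerate critical point at $\zeta=2y(b)/(\beta\tau)$. This lies in a compact subset of $\bC^*$ depending only on $u$, so we may assume that it is interior to our annulus. For large $j$, the difference of the actual graphs has a nondegenerate critical point nearby. Its critical value $V_j$ is continuous in $(a,b)$ and holomorphic in $\tau$, and
\[ V_j(a,b,\tau)\to\frac{x(a)}{\alpha}+\frac{\beta\tau^2}{4y(b)}. \]

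Consequently $V_j(a,b,1)=0$ follows from an equation
\[ \log x(a)+\log y(b)=\log(-\alpha\beta/4)+\delta_j(a,b), \]
where $\delta_j$ is continuous and tends to $0$ uniformly, and the logarithm on the right is the principal one. By \eqref{eq:paths}, the choice of $M$, and Brouwer's theorem, this equation has a solution in $[-M,M]^2$. The corresponding leaves have a quadratic tangency at the parameter $(\epsilon_j,t_j')$. It unfolds with nonzero speed because $\partial_\tau V_j\neq0$ for large $j$.
\end{proof}

It remains to pass from tangencies to folds.

\begin{proof}[Proof of Theorem \ref{th:A}]
Let $\varphi_t^u,\varphi_t^s$ parametrize the invariant manifolds of $p(t)$, and let $C_1$ bound the modulus of its expanding eigenvalue on $B$. Fix $v\in\{1,\sqrt{-1}\}$ and an integer $K\geq1$. Consider the set of $t$ for which there are integers $m,n$, a number $c'$ with $1\leq|c'|\leq C_1$, and an injective holomorphic map $\Psi:\{|\zeta|,|s|<K\}\to X_t$ such that
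\begin{equation}\label{eq:approx}
\operatorname{dist}\bigl(f_t^{-m}\Psi,\varphi_t^s(s)\bigr)<1/K,\qquad
\operatorname{dist}\bigl(f_t^{n}\Psi,\varphi_t^u(\zeta^2+c's+v)\bigr)<1/K.
\end{equation}
Let $B_{K,v}$ be its interior. If $t$ lies in all the sets $B_{K,v}$, then $p(t)$ has folds at $1$ and $\sqrt{-1}$, and $f_t$ is topologically rigid by Proposition \ref{prop:criterion}. So it suffices to show that each open set $B_{K,v}$ has full measure; it is then also dense.

Let $t_0$ be a tangency parameter, with coordinates as in \eqref{eq:tangency}. Take $\rho_j\to0$ and put $\Phi_j(\zeta,s,\tau)=(\rho_j^{1/2}\zeta,\rho_js,t_0+\rho_j\tau)$. Lemma \ref{lem:zoom}, applied to $F$ and $F^{-1}$, gives along a subsequence
\begin{equation}\label{eq:first}
F^{n_j}\Phi_j\to\varphi_1\bigl(\zeta^2+cs+\ell(\tau)\bigr),\qquad F^{-m_j}\Phi_j\to\varphi_2(s).
\end{equation}
Here $\varphi_1$ and $\varphi_2$ parametrize an unstable and a stable leaf of $\Lambda_{t_0}$. These cross $W^s(p(t_0))$ and $W^u(p(t_0))$ transversally at points $\varphi_1(w_0)$ and $\varphi_2(s_0)$.

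Let $u_0$ be the expanding eigenvalue of $p(t_0)$. By Lemma \ref{lem:saddle}, for a fixed integer $i$ and $k\to\infty$,
\[ f_{t_0}^k\varphi_1(w_0+u_0^{-k}z)\to\varphi_{t_0}^u(c_1z),\qquad
f_{t_0}^{-k-i}\varphi_2(s_0+u_0^{-k}z)\to\varphi_{t_0}^s(c_2z), \]
with $c_1c_2\neq0$. Choose $i$ so that $c'=cc_1/c_2$ satisfies $1\leq|c'|\leq C_1$. Choose $\tau_k$ with $\ell(\tau_k)=w_0-cs_0+u_0^{-k}v/c_1$, and put
\[ \Psi(\zeta,s)=\Phi_j\bigl((u_0^{-k}/c_1)^{1/2}\zeta,\ s_0+u_0^{-k}s/c_2,\ \tau\bigr). \]
For $\tau=\tau_k$, this substitution turns the argument of $\varphi_1$ in \eqref{eq:first} into
\[ w_0+u_0^{-k}(\zeta^2+c's+v)/c_1. \]
Fix $k$ large, and then a sufficiently small ball $O$ centred at $\tau_k$. For all large $j$ and all $\tau\in O$, the inequalities \eqref{eq:approx} hold at $t=t_0+\rho_j\tau$, with $n=n_j+k$ and $m=m_j+k+i$. That is,
\[ t_0+\rho_jO\subset B_{K,v}\quad\text{for all large $j$}. \]
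So $t_0$ is not a Lebesgue density point of $B\setminus B_{K,v}$. By Proposition \ref{prop:tangency}, this holds for every $t_0$ outside the hypersurface $t_1=0$. Hence $B\setminus B_{K,v}$ has measure zero.
\end{proof}

\subsection{Proof of Theorem \ref{th:B}}
Let $E$ be the given curve. We may assume that $f$ preserves $E$ and the $2$-form. Then $f|_E$ is $\zeta\mapsto\zeta/u$ with $|u|>1$. Its fixed points $q_+$ $(\zeta=0)$ and $q_-$ $(\zeta=\infty)$ are saddles with eigenvalues $u^{\pm1}$. Since $E$ meets no other periodic curve, $W^u(q_+)$ and $W^s(q_-)$ are Zariski dense. Let $\varphi_\pm$ parametrize them.

Given a conjugacy $h$, let $h_\pm$ be the induced homeomorphisms of $\bC$, and let $h_E$ be the one induced on $W^s(q_+)\subset E$. We may assume that $h_+$ preserves orientation.

Let $w_+$ and $w_-$ be normalized equations of $W^s(q_+)$ and $W^u(q_-)$. The ratio $dw_-/dw_+$ is a holomorphic function on $E\setminus\{q_\pm\}$, and $f^*$ multiplies it by $u^{-2}$. After rescaling $\varphi_-$, it is $\zeta^2$. Let $\Psi_n(\xi,\zeta)$ be the point near $E$ with coordinates $w_+=u^{-n}\xi$ and $\zeta$. By Lemma \ref{lem:saddle}, applied on larger and larger annuli,
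\begin{equation}\label{eq:web}
f^n\Psi_n\to\varphi_+(\xi),\qquad\Psi_n\to\zeta\in E,\qquad f^{-n}\Psi_n\to\varphi_-(\zeta^2\xi)\qquad\text{on }\bC\times\bC^*.
\end{equation}

\begin{lemma}\label{lem:power}
There are $a_\pm\in\bC^*$ and $\gamma\in\bC$ with $\operatorname{Re}\gamma>-1$ such that $h_\pm(\xi)=a_\pm\xi|\xi|^\gamma$.
\end{lemma}
\begin{proof}
Take retractions $\pi_+,\pi_E,\pi_-$ on $X'$ for the three curves, and put $\Theta_n=(\pi_+f'^n,\pi_E)$. Then $\Theta_nh\Psi_n$ converges to the homeomorphism $(h_+,h_E)$. By \eqref{eq:degree}, the maps $\Theta_n$ have holomorphic local inverses. The functions $\pi_-f'^{-n}\Theta_n^{-1}$ converge to a holomorphic function $J$ with
\[ J\bigl(h_+(\xi),h_E(\zeta)\bigr)=h_-(\zeta^2\xi). \]
For fixed $\zeta$, the map $J(\cdot,h_E(\zeta))$ is a holomorphic homeomorphism of $\bC$ fixing $0$, so it is linear. Thus $h_-(\zeta^2\xi)/h_+(\xi)$ is independent of $\xi$. It follows that $h_-$ is a multiple of $h_+$, and that $h_+/h_+(1)$ is a continuous automorphism of the group $\bC^*$. It preserves orientation and extends continuously to $0$, so it has the stated form.
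\end{proof}

\begin{proof}[Proof of Theorem \ref{th:B}]
By Theorem \ref{th:currents}(iii), the manifolds $W^u(q_+)$ and $W^s(q_-)$ cross transversally at some point $\varphi_+(z_0)=\varphi_-(y_0)$, and $z_0y_0\neq0$. By the last limit in \eqref{eq:web}, there are holomorphic functions $\xi_n(\zeta)\to y_0\zeta^{-2}$ and univalent functions $k_n(\zeta)\to z_0$ on $\bC^*$ such that
\[ f^{-n}\Psi_n(\xi_n(\zeta),\zeta)=\varphi_+(k_n(\zeta)). \]
The first limit gives $\varphi_+(u^{2n}k_n(\zeta))\to\varphi_+(y_0\zeta^{-2})$.

Every univalent function on $\bC^*$ is affine in $\zeta$ or in $\zeta^{-1}$. So Koebe's theorem yields, along a subsequence, numbers $a_n\to z_0$ and $b_n\to0$ with
\[ \varphi_+\bigl(u^{2n}(a_n+b_n\zeta)\bigr)\to\varphi_+(y_0\zeta^{\pm2})\qquad\text{on }\bC^*. \]
The map $h_+$ conjugates multiplication by $u$ to a linear map, and it is a smooth diffeomorphism near $z_0$. Hence Lemma \ref{lem:beltrami} applies, and $h_+(y_0\zeta^{\pm2})$ has constant Beltrami coefficient. By Lemma \ref{lem:power} this coefficient is $\frac{\gamma}{2+\gamma}\,\zeta/\bar\zeta$. Therefore $\gamma=0$, and $h$ is holomorphic along $W^u(q_+)$ and $W^s(q_-)$. Theorem \ref{th:currents}(iii) and Proposition \ref{prop:algebraic} show that $f$ is topologically rigid.

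Finally, the irreducible periodic curves of a Kummer automorphism are the $16$ disjoint exceptional curves, and each contains two saddle periodic points. This gives the last assertion.
\end{proof}

\end{document}
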